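# Cover times of planar grids, cylinders and tori: limit law, last vertex and moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhou recently found the limit law of the cover time of the $N\times N$ torus. We prove a limit law for rectangular grids with free boundary, for cylinders, and for tori of every aspect ratio. The convergence holds jointly with the cover times of subsets, the last visited vertex and the occupation field of the walk. The limit is directed by the critical chaos of that same field. We also prove uniform exponential tails, which give the expected cover time to third order.

## 1. Results

Let $\Sigma=I_1\times I_2$, where each $I_j$ is the interval $[0,b_j]$ or the circle $\mathbb R/b_j\mathbb Z$. Put $\Sigma^\circ=(0,b_1)\times(0,b_2)$. Let $V_N=\prod_j\{1,\dots,\lfloor b_jN\rfloor\}$, with nearest-neighbour edges that wrap around in the circle directions. The walk $X$ crosses each edge at rate $1/(2\pi)$, and $T_N$ is its cover time. Put
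$$L=\log N,\qquad t(z)=L(2L-\log L+z).$$
Write the hitting time of $x$ as $|V_N|\,t(\xi_N(x))$. Set $\xi_N(A)=\max_{x/N\in A}\xi_N(x)$ and $\xi_N=\xi_N(\Sigma)$, so that $T_N=|V_N|\,t(\xi_N)$. The centred occupation field is
$$h_N(f)=\frac1{2LN^2}\int_0^{T_N}\big(f(X_s/N)-\bar f_N\big)\,ds,$$
where $\bar f_N$ is the average of $f(\cdot/N)$ over $V_N$.

Let $h$ be the zero-average Gaussian free field on $\Sigma$ with covariance $2\pi(-\Delta)^{-1}$ and Neumann conditions on $\partial\Sigma$. With $h_\varepsilon$ its convolution with a fixed radial mollifier, the critical chaos on $\Sigma^\circ$ is
$$\mathcal Z^h(dx)=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\;\varepsilon^2e^{-2h_\varepsilon(x)}dx .$$
The *Cox process directed by* a random measure $\mu$ is the conditionally Poisson process with intensity $\mu(dx)e^{-z}dz$. Let $M_\mu(A)\in[-\infty,\infty]$ be its greatest height above $A$.

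**Theorem 1.** There is a universal constant $\kappa>0$ such that the following holds for every $\Sigma$ and all starting points. The mass $Z=\mathcal Z^h(\Sigma)$ is almost surely positive and finite.

**(a)** For Borel sets $A_j$ with Lebesgue-null boundaries and continuous $f_i$, finitely many of each,
$$\big((\xi_N(A_j))_j,\ X_{T_N}/N,\ (h_N(f_i))_i\big)\Rightarrow\big((M_{\kappa\mathcal Z^h}(A_j))_j,\ x^*,\ (h(f_i))_i\big),$$
where $x^*$ is the position of the highest point of the Cox process. In particular,
$$P(\xi_N\le z,\ X_{T_N}/N\in A_1)\to E\Big[\frac{\mathcal Z^h(A_1)}{Z}\,e^{-\kappa Ze^{-z}}\Big].$$

**(b)** There are $c,C>0$, depending only on $\Sigma$, such that $P(|\xi_N|>z)\le Ce^{-cz}$ for all $z\ge0$ and all large $N$. Hence all moments converge. With $\gamma_E$ Euler's constant,
$$ET_N=|V_N|L\big(2L-\log L+\gamma_E+E\log(\kappa Z)+o(1)\big),$$
$$\operatorname{Var}T_N\sim(|V_N|L)^2\big(\pi^2/6+\operatorname{Var}\log Z\big).$$

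### Previous results

On the square torus, the leading term is due to Dembo, Peres, Rosen and Zeitouni [DPRZ]. The second term is due to Abe [A], after Belius and Kistler [BK] for Brownian motion.

For planar domains with *wired* boundary, Louidor and Saglietti proved tightness [LS1] and then a joint limit for the cover time and last vertex [LS2]. They listed periodic and free boundary conditions as open, even for tightness, and conjectured a joint limit in both cases.

Zhou [Z] proved $P(\xi_N\le z)\to Ee^{-\kappa Ze^{-z}}$ on the $N\times N$ torus, for some constant $\kappa$. Dembo, Rosen and Zeitouni [DRZ] proved a shifted Gumbel limit for Brownian motion on the torus.

### What is new

1. We obtain the limit law with **free boundary**, in particular for the $N\times N$ grid. To our knowledge even tightness was open there. All aspect ratios are covered, with the same constant $\kappa$ as in the wired case.
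2. Already on the square torus, we obtain the last vertex and the cover times of subsets. We also identify the random shift as the chaos of the walk's own occupation field.
3. We obtain exponential tails and convergence of moments.

Zhou's theorem is a special case of (a), and it is not used in the proof. Our cover-time inputs are three results of [LS1, LS2], stated in Section 2.

The main tool is Lemma 3. After a loop soup is added, the excursions into a box are almost exactly Poisson given a Gaussian field outside it. This transfers results from wired boxes to other graphs.

## 2. Notation and quoted results

### Networks

A *network* is a finite connected weighted graph on $\mathcal V\cup\{o\}$. Its walk starts at the root $o$ and crosses each edge at a rate equal to its conductance. *Root time* is local time at $o$, and *level* $a\ge0$ means root time $a^2/2$. Excursions from $o$ form a Poisson process in root time.

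Let $\ell_t(x)$ be the time spent at $x$ by root time $t$. Let $t(\eta_N(x))$ be the root time of the first visit to $x$, and define $\eta_N(A)$ like $\xi_N(A)$. Put
$$Y_t(f)=\frac1{2LN^2}\sum_xf(x/N)(\ell_t(x)-t).$$
Let $G$ be the Green function killed at $o$, and $\phi$ the centred Gaussian field with covariance $G$. Root excursions hit $x$ at rate $1/G(x,x)$.

The *ring* of a lattice rectangle $U$ is the cycle of vertices at $\ell^\infty$-distance one from it. We call $U$ a *box* of the network if each vertex of $U$ and of its ring has just its four lattice edges, of conductance $1/(2\pi)$. Write $\Lambda_m=[-m,m]^2\cap\mathbb Z^2$.

Let $G_U$ be the Green function in $U$, and $\mathcal H\varphi$ the harmonic extension to $U$ of boundary data $\varphi$. For $x,y\in\partial U$, let $\mathsf n^U_{xy}$ be the intensity, per unit local time at $x$, of excursions through $U$ from $x$ to $y$. On unoriented excursions put
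$$\nu^U_\varphi=\tfrac12\sum_{x,y}\varphi_x\varphi_y\,\mathsf n^U_{xy},\qquad \nu^U=\sum_{x,y}\mathsf n^U_{xy}.$$
The *wired* network on $U$ contracts $\partial U$ to $o$. Its excursions up to root time $t$ have intensity $t\nu^U$. By reversibility,
$$\nu^U_\varphi(\text{time at }x)=\tfrac12(\mathcal H\varphi(x))^2,\qquad \nu^U_\varphi(\text{hit }x)=\frac{(\mathcal H\varphi(x))^2}{2G_U(x,x)}.\tag{1}$$

### Standard estimates

We use standard potential theory [LL]. Consider a rectangle with sides of order $m$, and points at distance of order $m$ from its boundary. There $G_U(x,y)=\log\frac m{1+|x-y|}+O(1)$, and exit probabilities are $O(1/m)$. Green functions converge to their continuum versions.

On a torus, the zero-average Green function of $V_N$ is $G_N(x,y)=\log\frac N{1+d(x,y)}+O(1)$. For the other graphs, reflection gives
$$G_N(x,y)=\sum_{y'}\log\frac N{1+d(x,y')}+O(1),\tag{2}$$
where $y'$ runs over the two or four images of $y$ in the doubled torus.

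For a union $U$ of non-adjacent boxes, $\phi=H+\phi^U$. Here $H=\mathcal H\phi$ is independent of the Dirichlet field $\phi^U$ and has covariance $G-G_U$.

Let $K'\subset K''$ be rectangles in one box, with all gaps of order $m$. If the covariance of $H$ is a constant plus $O(1)$ on $K''\cup\partial K''$, then
$$P(\operatorname{osc}_{K'}H>s)\le Ce^{-cs^2}.\tag{3}$$
Indeed, $\sup_{K'}|H-H_x|\le C\operatorname{avg}_{\partial K''}|H-H_x|$ for $x\in K'$, and Jensen's inequality applies.

### Wired rectangles

For an open rectangle $D$ centred at $0$, let $D_N=\{x:d(x/N,D^c)>1/N\}$. If $D$ has centre $c$, translate the centred version by $\lfloor Nc\rfloor$. Disjoint rectangles then give sets at $\ell^\infty$-distance at least two. Let $h^D$ be the Dirichlet free field in $D$, with covariance $G_D$. Put
$$r=L^{1/4},\qquad t^A=\tfrac12(2L-\tfrac34\log L)^2,\qquad t_*=t(-\tfrac14\log L).$$
Then $t(z)-t^A=L(\tfrac12\log L+z+o(1))$ and $t_*-t^A\sim\frac14L\log L$. The following results concern the wired network on $D_N$.

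**(A)** [LS1, Theorem 2.1] The variables $\eta_N(D)$ are tight.

**(B)** [LS1, Theorem 2.3] Let $\mathcal U_N$ be the unvisited set at root time $t^A$. Consider the balls of radius $\rho=e^{\lfloor L-r\rfloor}$ centred on $\lfloor\rho\rfloor\mathbb Z^2$. Only $O_P(\sqrt L)$ of them meet $\mathcal U_N$. The balls $B$ with $\operatorname{diam}(B\cap\mathcal U_N)>2e^r$ contain $o_P(\sqrt L)$ points of $\mathcal U_N$ in total.

Delete those points. Every point lies at depth at least $\rho/4$ in some ball, so any two remaining points are at distance at most $2e^r$ or at least $\rho/4$. Choosing one point per cluster gives a *skeleton* $\Xi_N\subset\mathcal U_N$ such that:

- $|\Xi_N|=O_P(\sqrt L)$;
- its points are at mutual distance at least $Ne^{-2r}$;
- all but $o_P(\sqrt L)$ points of $\mathcal U_N$ are within $2e^r$ of $\Xi_N$.

Put $\mu^D_N=L^{-1/2}\sum_{x\in\Xi_N}\delta_{x/N}$.

**(C)** [LS2, main theorems, §1.1] There is a universal $\kappa>0$ with the following property. Write the real cover time as $|D_N|t(\xi)$, and let $x$ be the last vertex. Then $(x/N,\xi)$ converges in law to the highest point of the Cox process directed by $\kappa e^{2\bar h}\mathcal Z^{h^D}$, where $\bar h$ is the average of $h^D$.

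The measure in [LS2] is the intensity of the *minima* of the discrete field, coupled to the average of that same field. This explains the opposite signs in $e^{2\bar h}$ and $e^{-2h}$. A few displays in [LS2] carry the sign appropriate to maxima.

### Gaussian chaos

The measure $\mathcal Z^{h^D}$ exists, and the usual normalisations agree up to a constant [DRSV, P, BL]. It almost surely charges every nonempty open set, and almost surely does not charge a given null set. For continuous $H$ we have $\mathcal Z^{h+H}=e^{-2H}\mathcal Z^h$. With the Markov property, this also constructs $\mathcal Z^h$ on $\Sigma^\circ$. Dilation by $s$ multiplies the measure by $s^4$.

By Wong [Wo], $P(\mathcal Z^{h^D}(K)>y)\le C_K/y$ for compact $K\subset D$. Write $\|\cdot\|$ for total mass. For a square $D$ of side $s$, it follows that
$$P(\|\mathcal Z^{h^D}\|>y)\le Cs^4/y.\tag{4}$$
To see this, put $D$ inside a larger square and write the larger field on $D$ as $h^D+H$. The variables $\int e^{\pm2H}d\mathcal Z^{h^D}$ have the same law and satisfy Wong's bound. Their sum is at least $2\|\mathcal Z^{h^D}\|$.

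**Lemma 2.** Let $d\in\{1,2\}$ and $b\ge0$. Let $\Gamma_{v,z}$ be centred Gaussian, with $v$ in a subset of $\{1,\dots,2^l\}^d$ and
$$\operatorname{Cov}(\Gamma_{v,z},\Gamma_{v',z'})=2d\log\frac{2^l}{1+|v-v'|}+b+O(1).$$
Put $S_p=\sum_v\operatorname{avg}_ze^{-p(\Gamma_{v,z}+2dl\log2)}$. Then
$$ES_1^{1/2}\le Ce^{b/8}(1+l)^{-1/4},\qquad ES_{4/3}^{9/16}\le Ce^{9b/32}(1+l)^{-1.1}.$$

*Proof.* Let $R_v$ be the $2^d$-ary branching random walk with $N(0,2d\log2)$ steps, and put $W_{l,p}=\sum_ve^{-p(R_v+2dl\log2)}$. This is the boundary case of Hu and Shi. Their Theorems 1.5 and 1.6 [HS] give, for $0<\theta<1$ and $p>1$,
$$EW_{l,1}^\theta=O(l^{-\theta/2}),\qquad EW_{l,p}^{\theta/p}=l^{-3\theta/2+o(1)}.$$
Add one independent $N(0,C)$ variable to all the $\Gamma_{v,z}$, and one independent $N(0,b)$ variable to all the $R_v$. The first covariance then dominates the second, and the variances differ by $O(1)$. Kahane's inequality [K] for the concave function $x^{\theta/p}$ gives $ES_p^{\theta/p}\le Ce^{\theta^2b/2}EW_{l,p}^{\theta/p}$. Take $(p,\theta)=(1,\frac12)$ and $(\frac43,\frac34)$. ∎

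## 3. Excursions into a box are almost Poisson

Let $U_i$ be boxes of a network at mutual $\ell^\infty$-distance at least two. Put $U=\bigcup U_i$ and $S=\mathcal V\setminus U$. Run the walk to level $a$, and add an independent loop soup of intensity $\frac12$ on $\mathcal V$, including one-point loops [LJ]. Let $\omega_i$ be the collection of excursions through $U_i$ made by the walk and by the loops that visit $S$.

Werner [We] showed that loop-soup excursions are conditionally Poisson subject to parity constraints; see also [LW]. We show that the constraints are negligible when the field on the ring is large.

**Lemma 3.** On an extension of the probability space there is a field $\Phi$, distributed as $(a+\phi)|_S$, with the following property. For a set $I$ of indices put
$$\epsilon_I=2\sum_{i\in I}\ \sum_{xy\text{ edge of ring }i}e^{-|\Phi_x\Phi_y|/\pi}.$$
On $\{\epsilon_I<1\}$, the law of $(\omega_i)_{i\in I}$ given $\Phi$ has a density in $[1-\epsilon_I,(1-\epsilon_I)^{-1}]$ with respect to independent Poisson processes of intensities $\nu^{U_i}_{|\Phi|}$.

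*Proof.* Let $\lambda_x$ be the total time spent at $x\in S$ by the walk and the loops. Let $c_{xy}$ be the conductances, $k_x=c_{xo}$, and $q_x$ the total jump rate. Put $\mathsf n=\sum_i\mathsf n^{U_i}$ and $\omega=\sum_i\omega_i$.

For $v\ge0$ on $S$ and $F\ge0$ on unoriented excursions, define matrices on $S$:
$$\mathsf A_{xy}=q_x1_{x=y}-c_{xy}-\mathsf n_{xy}(1),\qquad \mathsf B_{xy}=v_x1_{x=y}+\mathsf n_{xy}(1-e^{-F}).$$
Then $\mathsf A^{-1}=G|_{S\times S}$ and $\mathsf A\mathbf 1=k$. The matrix $\mathsf A+\mathsf B$ is minus the generator of a symmetric killed chain, so it is positive definite.

Sum over successive visits to $S$ and apply the exponential formula to the loops and the root excursions. This gives
$$Ee^{-\langle v,\lambda\rangle-\omega(F)}=\Big(\frac{\det\mathsf A}{\det(\mathsf A+\mathsf B)}\Big)^{1/2}\exp\Big\{\frac{a^2}2k^{T}\big((\mathsf A+\mathsf B)^{-1}-\mathsf A^{-1}\big)k\Big\}.$$
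The field $\Phi\sim(a+\phi)|_S$ has density proportional to $\exp(-\frac12\Phi^T\mathsf A\Phi+ak^T\Phi)$. So the right side equals $Ee^{-\Phi^T\mathsf B\Phi/2}$.

Taking $F=0$ shows that we may set $|\Phi|=\sqrt{2\lambda}$. Sample the signs from their conditional law given $|\Phi|$, using independent randomness.

Now let $F$ vanish on excursions in $U_i$ for $i\notin I$, and invert the Laplace transform in $v$. Given $|\Phi|=\varphi$, the conditional mean of $e^{-\omega(F)}$ is proportional to
$$\sum_{\sigma\in\{\pm1\}^S}w(\sigma)\exp\Big\{\sum_{i\in I}\int\sigma_{\gamma_-}\sigma_{\gamma_+}e^{-F(\gamma)}\nu^{U_i}_\varphi(d\gamma)\Big\}.$$
Here $\gamma_\pm$ are the endpoints of $\gamma$. The weight $w$ is that of a ferromagnetic Ising model with nonnegative external field. Its coupling on a ring edge $xy$ is at least $\varphi_x\varphi_y/(2\pi)$.

Expanding the exponential shows that the required density is proportional to $\langle\prod_\gamma\sigma_{\gamma_-}\sigma_{\gamma_+}\rangle_w$, the product running over $(\omega_i)_{i\in I}$. This product equals $1$ when the spins are constant on each ring. By Griffiths' inequality, the spins on a ring edge disagree with probability at most $e^{-\varphi_x\varphi_y/\pi}$. So the correlation lies in $[1-\epsilon_I,1]$. Normalising gives the claim. ∎

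We use the lemma with three simple facts.

**High rings.** Suppose the rings have $O(M^{3/2})$ vertices, the variances there are at most $\log M+C$, and $a\ge1.89\log M$. A union bound gives
$$P\big(\Phi\ge\tfrac1{10}\log M\text{ on all rings}\big)\ge1-CM^{-1/10}.\tag{5}$$
On this event $\epsilon_I=o(1)$ as $M\to\infty$.

**Removing loops.** The loops that visit $S$ spend mean time $\frac12(G-G_U)(x,x)$ at $x\in U$. They avoid $x$ with probability $\rho_x=(G_U(x,x)/G(x,x))^{1/2}$ [LJ]. Let $E'$ be a random subset of a fixed set $E\subset U$, determined by the walk. Looking at its first point gives
$$P(E'\text{ has a point avoided by these loops})\ge P(E'\ne\emptyset)\min_{x\in E}\rho_x.\tag{6}$$

**Smoothing the boundary data.** Let $K\subset K'$ be rectangles in a single box $U$, with all sides and gaps comparable. The *$K$-trace* of an excursion is its part between the first and last visits to $K$.

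By reversibility, the intensity under $\nu_\varphi^U$ of $K$-traces with endpoints $u,u'$ is $\frac12\Psi(u)\Psi(u')$ times their intensity under $\nu^U$. Here $\Psi(u)$ is the mean of $\varphi$ at the exit point of a walk from $u$ conditioned not to return to $K$. For every constant $b$,
$$\sup|\Psi-b|\le C\sup_{K'}|\mathcal H\varphi-b|.\tag{7}$$
Indeed, the conditioned walk crosses the inner boundary of $K'$. From a point $w$ there, the unconditioned walk leaves $U$ before hitting $K$ with probability at least $c$. The expectation of $\varphi-b$ on that event is $(\mathcal H\varphi-b)(w)$ minus the expectation of $\mathcal H\varphi-b$ at the entrance point of $K$ on the complementary event.

## 4. Transfer from wired rectangles

The next lemma is a version of "Phase B" of [CLS, LS1] with variable intensity.

Let $\mathcal U_N$ be a random set with a skeleton as in (B), and suppose its skeleton measures satisfy $\mu_N\Rightarrow\mu$. Take an independent Poisson process of paths with labels in $[-\infty,\infty)$. Let $\Pi_z$ be the intensity of paths with label at most $z$. For each fixed $z$, assume that uniformly for $x/N,y/N$ in a compact set $K$:

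1. $\Pi_z(\text{hit }x)=\frac12\log L+z+\vartheta(x/N)+o(1)$, with $\vartheta$ continuous;
2. $\Pi_z(\text{hit }x\text{ and }y)=o(1)$ if $|x-y|\ge Ne^{-2r}$;
3. $\Pi_z(\text{hit }x\text{ but not all of }B(x,2e^r))=o(1)$.

**Lemma 4.** Let $A_j$ be finitely many disjoint sets with closures in the interior of $K$ and with $\mu(\partial A_j)=0$ almost surely. Given $\mathcal U_N$, the probability that each $\mathcal U_N\cap NA_j$ is covered by paths of label at most $z_j$ is
$$\exp\Big\{-\sum_je^{-z_j}\int_{A_j}e^{-\vartheta}d\mu_N\Big\}+o_P(1).$$

*Proof.* By conditions 1 and 3, the probability that no single path of label at most $z$ covers $B(x,2e^r)$ is $O(L^{-1/2})$. It exceeds the probability that $x$ is unhit by $o(L^{-1/2})$.

We may therefore discard the $o_P(\sqrt L)$ exceptional points and the $o_P(\sqrt L)$ clusters near the boundaries of the $A_j$. We may also replace each remaining cluster by its skeleton point.

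By conditions 1 and 2, any fixed number of distinct skeleton points are all unhit with probability $1+o(1)$ times the product of their individual probabilities. Factorial moments now give the Poisson approximation. ∎

Conditions 2 and 3 hold whenever $\Pi_z$ is at most $CL\log L$ times an excursion measure whose Green function is $\log\frac N{1+|x-y|}+O(1)$ on a lattice neighbourhood of $NK$. To check this, note that the mass of paths hitting $x$ is then $O(\log L)$. After hitting $x$, an excursion hits a far point $y$ with probability $O(r/L)$, which gives condition 2.

For condition 3, measure time by local time at $x$. The planar walk hits a given point of $B(x,2e^r)$ at rate at least $c/r$, and leaves $B(x,\delta N)$ at rate $O(1/L)$. A union bound at local time $C'r^2$ shows that it covers the small ball first, except with probability $O(r^2/L)$.

In a wired rectangle let $f\in C(\bar D)$ and $F(\gamma)=N^{-2}\int f(\gamma_s/N)\,ds$. Kac's moment formula gives
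$$\nu^{D_N}(|F|^j)\le j!\,(C\|f\|_\infty)^j\quad(j\ge1),\qquad\nu^{D_N}(F^2)\to2\langle f,G_Df\rangle.\tag{8}$$
Hence $Ee^{Y_t(f)}\to e^{\langle f,G_Df\rangle/2}$ whenever $t\sim2L^2$.

Call a sequence of $N$ *good* if, for every rectangle $D$ with rational sides, $(\mu_N^D,Y_{t^A})$ converges in law along it to some pair $(\mu^D,h^D)$. We use vague convergence on $D$ for the measure and finite-dimensional convergence for the field. By (B), every sequence has a good subsequence, and $\mu^D$ is finite.

**Proposition 5.** Let $D_i$ be finitely many disjoint open rectangles with rational sides, and let $D=\bigcup D_i$. Consider networks in which the $U_i=(D_i)_N$ are boxes. Assume:

- $G(x,y)=\log\frac N{1+|x-y|}+O(1)$ on the union of the boxes and rings;
- $H_N=\mathcal H\phi(N\,\cdot)$ converges in law to $H$, locally uniformly on $D$.

Let $(\mu,h^D)$ be the sum of independent copies of the $(\mu^{D_i},h^{D_i})$, independent of $H$. Along a good sequence,
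$$\big((\eta_N(A_j))_j,\ Y_{t_*}\big)\Rightarrow\big((M_{e^{-2H}\mu}(A_j))_j,\ H+h^D\big).$$
Here $A_j\Subset D$, $\mu(\partial A_j)=0$ almost surely, and the test functions lie in $C_c(D)$.

*Proof.* We may assume the $A_j$ are disjoint. Choose closed rectangles $K_i\subset D_i$ whose interiors contain the closures of the $A_j$ and the supports of the test functions.

Apply Lemma 3 with $a=\sqrt{2t_*}$. On $NK_i$ we have $G-G_U=O(1)$. So the loops change $Y_{t_*}$ by $o_P(1)$, and by (6) they change each covering event with probability $o(1)$.

By (5), we may treat the $\omega_i$ as Poisson with intensities $\nu_\Phi^{U_i}$. Condition on $\Phi$. By Skorokhod's theorem we may assume $H_N\to H$.

By (7), the $NK_i$-traces have density $t_*+O(L)\in[t^A,t^A+L\log L]$ with respect to $\nu^{U_i}$. So they split into independent parts: the traces of wired walks run to root time $t^A$, and a remainder.

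Give the remainder the label $-\infty$. Give a root excursion at root time $t(z)>t_*$ the label $z$. By (1),
$$\Pi_z(\text{hit }x)=\frac{\frac12(a+H_N(x/N))^2-t^A}{G_U(x,x)}+\frac{t(z)-t_*}{G(x,x)}=\tfrac12\log L+z+2H(x/N)+o(1).$$
Lemma 4 applies with $\vartheta=2H$.

Again by (1), the remainder spends mean time $t_*-t^A+2LH(x/N)+o(L)$ at $x$. Its contribution to $Y_{t_*}(f)$ has variance $O(\log L/L)$. Thus $Y_{t_*}(f)$ equals the sum of the wired fields $Y_{t^A}(f)$, plus $H(f)+o_P(1)$. Integrating over $\Phi$ finishes the proof. ∎

## 5. Identifying the wired limit

Result (C) describes only the highest point. We now recover from it the whole measure, jointly with the field. The argument borrows the Gibbs–Markov uniqueness method of [BL] and the Cameron–Martin viewpoint of [S].

**Proposition 6.** The full sequence is good, and $(\mu^D,h^D)$ has the law of $(\kappa\mathcal Z^{h^D},h^D)$.

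*Proof.* Fix a good sequence. In this proof write $(\mu,h)=(\mu^D,h^D)$, $\mathcal Z=\kappa\mathcal Z^h$ and $\nu=\nu^{D_N}$.

**Step 1: the limit in root time.** Lemma 4 with $\vartheta=0$ gives, in the wired network,
$$\big((\eta_N(A_j))_j,Y_{t^A}\big)\Rightarrow\big((M_\mu(A_j))_j,h\big).\tag{9}$$
By Doob's inequality and (8), $Y_t(f)-Y_{t^A}(f)=o_P(1)$ uniformly for $t\in[t^A,t^A+L\log L]$.

**Step 2: tilting.** Let $f\in C(\bar D)$ have small supremum norm, and let $F$ be as in (8). Weighting by $e^{Y_{t_*}(f)}$ changes the intensity of excursions up to root time $t_*$ into $t_*e^{F/2L}\nu$.

By (8), $\nu(e^{|F|/2L};|F|>\frac15\log L)=O(L^{-3})$. Up to total variation $o(1)$, the tilted intensity is therefore $t^A\nu+\nu_1$, where
$$\nu_1=(t_*e^{F/2L}-t^A)\,1_{\{|F|\le\frac15\log L\}}\,\nu,\qquad 0\le\nu_1\le(L\log L)\,\nu.$$
Applying (1) in $D_N\setminus\{x\}$ gives
$$\nu(\text{time at }y;\ \text{hit }x)=1-\big(1-G(y,x)/G(x,x)\big)^2.$$
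Hence $\nu(F;\text{hit }x)=2G_Df(x/N)/L+o(1/L)$ on compact sets. Expand the exponential in $\nu_1$. The quadratic remainder contributes $O(L^{-1/2})$, by Cauchy–Schwarz and (8). So
$$\nu_1(\text{hit }x)=(t_*-t^A)/L+2G_Df(x/N)+o(1).$$

Apply Lemma 4 under the tilted law, with $\vartheta=2G_Df$. The weights are bounded in $L^2$, so comparison with (9) gives
$$E\big[e^{h(f)}e^{-\mu(g)}\big]=e^{\langle f,G_Df\rangle/2}\,E\,e^{-\mu(ge^{-2G_Df})}\tag{10}$$
for $g=\sum_je^{-z_j}1_{A_j}$. Such functions determine the law of a random measure.

Using (10) with $f+f'$, for all small $f'$, gives a joint statement. Under the weight $e^{h(f)-\langle f,G_Df\rangle/2}$, the pair $(\mu,h)$ has the law of $(e^{-2G_Df}\mu,\,h+G_Df)$.

Put $\psi=G_D1/\overline{G_D1}$ and $\hat\mu=e^{2\psi\bar h}\mu$. For constant $f$, the transformation above fixes $\hat\mu$. So the law of $\hat\mu$ is unchanged by small exponential tilts in $\bar h$. Hence $\hat\mu$ is independent of $\bar h$.

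By the Cameron–Martin theorem, all of this also holds with $\mathcal Z$ in place of $\mu$.

**Step 3: using (C).** Real time at root time $t$ equals $(|D_N|+1)t+2LN^2Y_t(1)$. By Step 1, the rescaled real cover times of sets $A_j\Subset D$ converge to $M_{\tilde\mu}(A_j)$, where $\tilde\mu=e^{2\bar h}\mu$.

By (C), the last vertex lies in a large compact subset of $D$ with probability close to one. So the Cox processes directed by $\tilde\mu$ and by $\tilde{\mathcal Z}=e^{2\bar h}\mathcal Z$ have highest points with the same law.

For a directing measure $\rho$, that law is $E[\rho(dx)e^{-z}\exp(-e^{-z}\|\rho\|)]\,dz$. By uniqueness of Laplace transforms, $\|\tilde\mu\|$ and $\|\tilde{\mathcal Z}\|$ have the same law, and
$$m_{\tilde\mu}=m_{\tilde{\mathcal Z}},\qquad\text{where }\ m_\rho(g,y)=E[\rho(g);\|\rho\|\le y].$$

**Step 4: small squares.** Let $D$ be a square of side $s$. The constants in this step are absolute, because $\|\psi\|_\infty$ and $\operatorname{Var}\bar h$ do not depend on $s$. Call $\rho$ *light* if $P(\|\rho\|>y)\le Cs^4/y$ for all $y$.

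Suppose $\rho=w\hat\rho$, where $w=e^{u\bar h}$, the function $u$ is bounded, and $\hat\rho$ is independent of $\bar h$. Conditioning on $\bar h$ shows that $\rho$ is light if and only if $\hat\rho$ is. In that case
$$|m_\rho(g,y)-m_{\hat\rho}(g\,Ew,y)|\le Cs^4\|g\|_\infty.$$
Indeed, put $\beta=e^{\|u\|_\infty|\bar h|}$. The two truncations differ only if $y/\beta\le\|\hat\rho\|\le y\beta$. Given $\bar h$, this range contributes at most $Cs^4(1+\log\beta)$ to the mean of $\|\hat\rho\|$. Multiply by $\beta\|g\|_\infty$ and integrate.

Apply this with $u=-2\psi$ and $u=2-2\psi$, to both $\mu$ and $\mathcal Z$. By (4) and Step 3, both measures are light and $|m_\mu(g,y)-m_{\mathcal Z}(g,y)|\le Cs^4\|g\|_\infty$.

For light $\rho$ and $0\le g\le1/y$,
$$|1-Ee^{-\rho(g)}-m_\rho(g,y)|\le E\min(1,\|\rho\|/y)^2\le Cs^4/y.$$
Therefore, for every bounded $g\ge0$,
$$|Ee^{-\mu(g)}-Ee^{-\mathcal Z(g)}|\le Cs^4\|g\|_\infty.\tag{11}$$

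**Step 5: general rectangles.** Fix $0\le g\in C_c(D)$. Take a square grid of small rational mesh $s$, with any shift. Let $D_v$ be its open squares that meet the support of $g$.

Compare (9) with Proposition 5, applied in the wired network on $D_N$. This shows that $\mu$, restricted to $\bigcup D_v$, has the law of $e^{-2H}\sum_v\mu^{D_v}$ with independent terms. Here $H$ is the harmonic part of $h^D$. The same decomposition holds for $\mathcal Z$.

Let $K_v\subset K_v'\subset D_v$ be concentric squares of sides $(1-\delta)s$ and $(1-\delta/2)s$, and put $K=\bigcup K_v$. Condition on $H$ and apply (11) in each square. Since $e^{-2H}$ is subharmonic,
$$|Ee^{-\mu(g1_K)}-Ee^{-\mathcal Z(g1_K)}|\le E\min\Big\{1,\ C_{g,\delta}\sum_vs^4\operatorname{avg}_{K_v'}e^{-2H}\Big\}.$$
By Lemma 2 with $d=2$ and $\Gamma=2H$, this tends to zero as $s\to0$, uniformly in the shift.

Now average over a uniform shift. Replacing $g1_K$ by $g$ costs at most $E\min(1,2\delta\mu(g))$, and similarly for $\mathcal Z$. Let $s\to0$ and then $\delta\to0$. Thus $\mu$ and $\mathcal Z$ have the same law. Identity (10) then determines the joint law with $h$. Every good sequence has the same limit, so the full sequence is good. ∎

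## 6. Uniform bounds for boxes

Put
$$p=\tfrac43,\qquad n_m=\log(m+2),\qquad\alpha_m=2n_m-\tfrac12\log n_m.$$
Let $q_m(a)$ be the probability that the wired walk on $\Lambda_{8m}$ has not covered $\Lambda_m$ at level $a$. By (9) and Proposition 6,
$$\liminf_{m\to\infty}q_m(\alpha_m)>0.\tag{12}$$

**Lemma 7.** For all $m\ge1$ and $a\ge0$, $\ q_m(a)\le Ce^{-p(a-\alpha_m)}$.

*Proof.* In the spirit of [DZ], we show that a heavier tail would contradict tightness in a larger box.

Let $j\le m$ be large, and put $k=\log j$ and $M=60jm$. In the wired network on $\Lambda_M$, take the boxes $20mv+\Lambda_{8m}$ for $v\in\{1,\dots,j\}^2$. The values $H_v$ of $\mathcal H\phi$ at their centres have covariance $\log\frac j{1+|v-v'|}+O(1)$. The variable
$$j^{-2}\sum_ve^{-H_v-\operatorname{Var}H_v/2}\,1_{\{|H_v+k|\le k^{2/3}\}}$$
has mean tending to $1$ as $j\to\infty$, and bounded second moment. So it exceeds $\frac12$ with probability at least an absolute constant $c_0>0$. In that case at least $e^{1.4k}$ indices satisfy $H_v\le-k+k^{2/3}$.

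By (A), choose $A\ge0$ so that $\Lambda_M$ is covered at level $\alpha_M+A$ with probability at least $1-c_0/4$. Apply Lemma 3 at this level.

Intersect the event above with the event in (5), and with the event that every oscillation in (3) is at most $k^{2/3}$. For $j\ge j_0$, the resulting event $E$ has probability at least $c_0/2$.

Since $\alpha_M\le\alpha_m+2k+C$, estimate (7) shows that on $E$ at least $e^{1.4k}$ boxes have $0<\Psi\le\alpha_m+1.01k$. Hence
$$\tfrac12\le P(\Lambda_M\text{ covered}\mid E)\le2\big(1-q_m(\alpha_m+1.01k)\big)^{e^{1.4k}}.$$
So $q_m(\alpha_m+1.01k)\le2e^{-1.4k}$. By monotonicity, the lemma holds when $a-\alpha_m\le\log m$.

For larger $a$, use a union bound and $a^2/(2g)\ge2a-2g$:
$$q_m(a)\le Cm^2e^{-a^2/(2(n_m+C))}\le Cn_me^{-2(a-\alpha_m)}\le Ce^{-p(a-\alpha_m)}.\qquad∎$$

**Lemma 8.** Suppose $G(x,x)\le CL$. Let $y+\Lambda_{32m}$, $y\in\mathcal Y$, be non-adjacent boxes, and let $H$ be the harmonic part of $\phi$ in their union. For $0<\theta\le p$, the probability that $\bigcup_y(y+\Lambda_m)$ is not covered at level $a$ is at most
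$$C\Big(\frac L{n_m}\Big)^{1/2}e^{-\theta(a-\alpha_m)}\,E\Big[\Big(\sum_{y\in\mathcal Y}\operatorname{avg}_{z\in y+\partial\Lambda_{16m}}e^{-pH(z)}\Big)^{\theta/p}\Big].$$
For $m=0$ the same bound holds for any vertex set $\mathcal Y$, with $e^{-p\phi(y)}$ in place of the average.

*Proof.* Let $m\ge1$. For data $\varphi$ on the ring of $\Lambda_{8m}$, put $R(\varphi)=1$ if $\min\varphi<C_1\sqrt{n_m}$. Otherwise let $R(\varphi)$ be the probability that a Poisson process of intensity $\nu_\varphi^{\Lambda_{8m}}$ fails to cover $\Lambda_m$. Choose $C_1$ so that the error $\epsilon$ of Lemma 3 for this ring is at most $\frac12$ in the second case. The function $R$ is nonincreasing.

We claim that for every real $b$,
$$ER(b+\phi^{\Lambda_{32m}})\le Ce^{-p(b-\alpha_m)}.\tag{13}$$
The first case in the definition of $R$ has probability at most $Cm\exp\{-p(b-C_1\sqrt{n_m})+p^2n_m/2\}$. This suffices, because $1+p^2/2-2p<0$. In the second case $R\le q_m(\min\Psi)$. By (7) and (3), $\sup|\Psi-b|$ has uniform Gaussian tails. Lemma 7 now gives (13).

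Apply Lemma 3 to the boxes $y+\Lambda_{8m}$, one index at a time. Given $\Phi$, the probability that the walk and loops fail to cover some $y+\Lambda_m$ is at most $\min(1,2\sum_yR_y(\Phi))$, where $R_y$ is the translate of $R$.

Next condition on $H$. Use monotonicity and (13), with $b=a+\min_{\text{ring}}H$. By subharmonicity, $e^{-p\min_{\text{ring}}H}$ is at most $C$ times the stated average. Use $\min(1,x)\le x^{\theta/p}$. Finally remove the loops by (6), at cost $C(L/n_m)^{1/2}$.

For $m=0$, use the isomorphism $\ell_{a^2/2}+\frac12\phi'^2\overset d=\frac12(a+\phi)^2$ of [EKMRS], where $\phi'$ is a copy of $\phi$ independent of the walk. Since $P(|\phi'(y)|\le1)\ge cL^{-1/2}$, the probability in question is at most $C\sqrt L\,P(\min_{\mathcal Y}(a+\phi)\le1)$. This gives the same bound. ∎

## 7. Giving the walk a root

The walk on $V_N$ has no root. We create one by an exact splitting of Athreya–Ney–Nummelin type.

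Fix a closed square in $\Sigma^\circ$, and let $W$ be its lattice version. Constants may depend on this square. Let $J$ be the middle third of one side of $\partial W$. Then
$$\mathsf n^W_{xy}(1)\ge k_0|J|^{-2}\qquad(x,y\in J)$$
for a constant $k_0>0$.

To see this, note that the left side is a constant times $G_W(x',y')$, where $x',y'$ are the neighbours of $x,y$ in $W$. Since $|\sin j\theta|\le j\sin\theta$ on $[0,\pi]$, the first eigenfunction dominates the killed heat kernel after time $CN^2$. That eigenfunction, normalised in $\ell^2$, is of order $N^{-2}$ at $x'$ and $y'$. Integrating in time gives $G_W(x',y')\ge cN^{-2}$.

Mark each excursion of $X$ through $W$ from $x\in J$ to $y\in J$ independently, with probability $k_0|J|^{-2}/\mathsf n_{xy}^W(1)$. Replace each marked excursion by a visit to a new vertex $o$, with an independent exponential holding time of rate $k_0$. Replace the other excursions through $W$ by instantaneous jumps.

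The result is the walk of a network with $\mathcal V=V_N\setminus W$. Its conductances are $k_0/|J|$ between $o$ and each $x\in J$, and otherwise
$$c_{xy}+\mathsf n^W_{xy}(1)-k_0|J|^{-2}1_{\{x,y\in J\}}.$$
We start root time at the end $\tau_0$ of the first marked excursion. Let $\tau(t)$ be the real time of $X$ at root time $t$.

**Lemma 9.** The field $\phi$ has the same increments as the zero-average free field on $V_N$, and $G=G_N+O(1)$. For $0\le t\le3L^2$ and $1\le y\le L$,
$$P\big(|\tau(t)/|V_N|-t|>yL\big)\le Ce^{-cy^2}.\tag{14}$$
Moreover, uniformly for $t\in[t_*,t_*+L\log L]$,
$$\tau(t)-\tau(t_*)=|V_N|(t-t_*)+o_P(N^2L).\tag{15}$$

*Proof.* The Dirichlet form of the network is the trace on $\mathcal V$ of the form of $V_N$, plus $k_0(\operatorname{avg}_Jf-f(o))^2$. So $\phi$ is the zero-average field, minus its average over $J$, plus an independent $N(0,1/k_0)$ constant. By (2), $\operatorname{avg}_{y\in J}G_N(x,y)=O(1)$. This proves the first sentence.

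Let $x\in\mathcal V$. The mean time spent in $\mathcal V$ before $\tau_0$ is $\sum_yG(x,y)=O(N^2)$. An excursion into $W$ has mean duration $O(N)$, so the mean time spent in $W$ is at most $CN\sum_{y\in\partial W}G(x,y)=O(N^2)$. Starting inside $W$ adds $O(N^2)$. By the Markov property, $\tau_0/N^2$ has uniform exponential tails.

The endpoints of the marked excursions are independent and uniform on $J$. So the real times between the ends of consecutive marked excursions form a stationary 1-dependent sequence with these exponential tails. The number of them by root time $t$ is an independent Poisson process of rate $k_0$.

Counting measure is invariant for both walks, so their mean is $|V_N|/k_0$ by the ergodic theorem. Apply Bernstein's and Kolmogorov's inequalities to the Poisson process, and to the odd and even terms separately. This gives (14) and (15). ∎

## 8. The free boundary and the tails

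Fix two disjoint squares, giving two networks as in Section 7. Every sufficiently small lattice square that stays away from the boundary of $V_N$ is a box in at least one of them. We consider covering at level $\alpha_N+y$.

### The bulk

Take a square $x+\Lambda_m$ with $m=\lfloor sN\rfloor$, at distance at least $\delta N$ from the boundary, where $s\le s_0(\delta)$. In Lemma 8 we then have $\operatorname{Var}H\le\log(1/s)+C_\delta$. Take $\theta=1$ and use Jensen's inequality. For large $N$,
$$P(x+\Lambda_m\text{ not covered})\le C_\delta\,s^{2-p/2}e^{-y}=C_\delta\,s^{4/3}e^{-y}.\tag{16}$$

### The boundary

On a free boundary the variance doubles, while there are only $O(N)$ vertices. The boundary therefore competes with the bulk at leading order. It loses because of the polynomial factor in Lemma 2.

**Proposition 10.** For small $\delta$, the probability that some vertex within $\delta N$ of the boundary is unvisited at level $\alpha_N+y$ is at most
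$$Ce^{-3y/4}\big((\log(1/\delta))^{-1/10}+L^{-1/10}\big).$$

*Proof.* Let layer $j$ consist of the vertices for which one plus the distance to the boundary lies in $[2^j,2^{j+1})$. Put $m=2^{j-7}$ if $j\ge7$, and $m=0$ otherwise. Cover the layer by translates of $\Lambda_m$ with centres in the layer.

Assign each centre to its nearest side and nearest corner. The centres can be arranged in $O(1)$ rows parallel to their sides, each with spacing $100(m+1)$. Split each row into groups $i\ge0$, where group $i$ is at distance of order $2^{-i}N$ from its corner. On a cylinder, cut each row into four arcs and take only $i=0$.

A group is indexed by $v$ in a subset of $\{1,\dots,2^l\}$, where $2^{i+l}\asymp N/(m+1)$. We compute the covariance in Lemma 8 from (2), subtracting the Green function of the box when $v=v'$. The point itself and its reflection in the nearest side each contribute $\log\frac N{(m+1)(1+|v-v'|)}+O(1)$. The other two images, if present, each contribute $i\log2+O(1)$. So the covariance is
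$$2\log\frac{2^l}{1+|v-v'|}+4i\log2+O(1).$$
Also $\alpha_N-\alpha_m=2(i+l)\log2-\frac12\log(L/n_m)+O(1)$.

Apply Lemma 8 with $\theta=\frac34$, and Lemma 2 with $d=1$ and $b=4i\log2$. The group fails to be covered with probability at most
$$Ce^{-3y/4}(L/n_m)^{7/8}\,2^{-3i/2}\,2^{9i/8}\,(1+l)^{-1.1}.$$
Sum over $i$, using $n_m\asymp j+1$ and $i+l=\log_2N-j+O(1)$. Layer $j$ contributes at most
$$Ce^{-3y/4}\Big(\frac L{j+1}\Big)^{7/8}(\log_2N-j)^{-1.1}.$$
The layers with $\frac12\log_2N\le j\le\log_2(2\delta N)$ give $Ce^{-3y/4}(\log(1/\delta))^{-1/10}$ in total. The remaining layers give $Ce^{-3y/4}L^{-1/10}$. ∎

Fix $x_0\in\Sigma$, and let $E_\delta$ be the $\delta$-neighbourhood of $(\Sigma\setminus\Sigma^\circ)\cup\{x_0\}$. For every real $z$,
$$\lim_{\delta\to0}\limsup_{N\to\infty}P(\xi_N(E_\delta)>z)=0.\tag{17}$$
Indeed, (14) reduces this to root time. Remove a thin boundary strip by Proposition 10. For small $\delta$, the rest of $E_\delta$ is covered by $O(1/s)$ squares of side $s$. By (16), these contribute $O(s^{1/3})$.

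### Proof of the tail bound in Theorem 1(b)

*Right tail.* For $0\le z\le L$ we have $\sqrt{2t(z)}\ge\alpha_N+z/3-C$. Use Proposition 10 with fixed $\delta$, and (16) for a bounded number of squares, at root time $t(z/2)$. Together with (14), this gives $P(\xi_N>z)\le Ce^{-cz}$ for $z\le L$, uniformly in the starting point. Restarting the walk at multiples of $|V_N|t(L)$ extends the bound to all $z$.

*Left tail.* By (2), all mean hitting times are $O(N^2L)$. A walk started uniformly on $J$ therefore reaches any given starting point within time $CN^2L$ with probability at least $\frac12$. At the cost of a factor $2$ and a bounded shift in $z$, we may thus start uniformly on $J$ and take $\tau_0=0$.

Let $y\le L/10$ be a large integer. In a fixed bulk region away from $W$, place $y$ separated translates of $\Lambda_{8m}$, with $m=\lfloor cN/y\rfloor$. Apply Lemma 3 at level $\alpha_N-y$.

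The harmonic parts have variance at most $\log y+C$. By (3), (5) and (7), outside an event of probability $Ce^{-y}$, the error in Lemma 3 is at most $\frac12$ and every box has
$$0<\Psi\le\alpha_N-y/2\le\alpha_m.$$
By (12), the probability of covering all the boxes is at most $2(1-c)^y+Ce^{-y}$.

Since $\sqrt{2t(-z/2)}\le\alpha_N-z/4+C$, estimate (14) gives $P(\xi_N<-z)\le Ce^{-cz}$ for $z\le L/4$. Because $\xi_N\ge-2L$, decreasing $c$ extends this to all $z$. ∎

## 9. Proof of Theorem 1(a)

By passing to subsequences, assume that $X_0/N\to x_0$.

**The occupation field.** Put $u=N^{-2}G_Nf(\cdot/N)$, which is bounded by (2). The process
$$u(X_s)+N^{-2}\int_0^s\big(f(X_{s'}/N)-\bar f_N\big)\,ds'$$
is a martingale. The spectral gap is of order $N^{-2}$. So in stationarity the variance of the martingale grows at rate at most $CN^{-2}$ times the variance of $f(\cdot/N)$ on $V_N$.

The walk can be coupled with a stationary walk after a time $O_P(N^2)$. Doob's inequality and the tail bound therefore give two facts.

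- Replacing $T_N$ by any random time $(2+o_P(1))|V_N|L^2$ changes $h_N(f)$ by $o_P(1)$.
- For every constant $b$,
$$\limsup_NP(|h_N(f)|>\varepsilon)\le C\varepsilon^{-2}\|f-b\|^2_{L^2(\Sigma)}.\tag{18}$$

**Compact sets.** Fix a rectangle $D\Subset\Sigma^\circ$ with rational sides, and place the square $W$ outside $\bar D$. First take $A_j\Subset D\setminus\{x_0\}$ and $f_i\in C_c(D)$.

By Lemma 9, (3) and the gradient estimate for harmonic functions, $H_N$ is tight, locally uniformly on $D$. Any subsequential limit $H$ is Gaussian. By convergence of Green functions, $\tilde h=H+h^D$ has the law of $h|_D$ modulo additive constants. Propositions 5 and 6 give
$$\big((\eta_N(A_j))_j,\ Y_{t_*}\big)\Rightarrow\big((M_{\kappa\mathcal Z^{\tilde h}}(A_j))_j,\ \tilde h\big).$$

The path before the first marked excursion is independent of the path after it. It hits a given $x\in NA_j$ with probability $O(1/L)$, by the formula $G(\cdot,x)/G(x,x)$. So with probability tending to one, it misses the vertex of $NA_j$ that the later path visits last.

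Put $\Delta_N=(\tau(t_*)/|V_N|-t_*)/(2L)$, which is tight by (14). By (15) and the first fact above,
$$\xi_N(A_j)=\eta_N(A_j)+2\Delta_N+o_P(1),\qquad h_N(f)=Y_{t_*}(f)-\Delta_N\!\int\! f+o_P(1)$$
for $f\in C_c(D)$. The first relation is understood in the topology of $[-\infty,\infty)$.

Take $\chi\in C_c(D)$ with $\int\chi=1$. Then $\Delta_N=Y_{t_*}(\chi)-h_N(\chi)+o_P(1)$. Eliminating $\Delta_N$ gives
$$\Big(\xi_N(A_j)+2h_N(\chi),\ h_N(f_i)-h_N(\chi)\!\int\! f_i\Big)_{j,i}\Rightarrow\Big(M_{\kappa\mathcal Z^h}(A_j)+2h(\chi),\ h(f_i)-h(\chi)\!\int\! f_i\Big)_{j,i}.$$
We have replaced $\tilde h$ by $h$ because the law of the right side is unchanged when a constant is added to the field. In particular, the limit does not depend on the subsequence or on $W$.

Now let $D\uparrow\Sigma^\circ$ and $\chi\to1/|\Sigma|$ in $L^2$. By (18), the terms containing $\chi$ vanish. The same estimate extends the convergence to all continuous $f_i$.

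**All sets.** We now have joint convergence for sets $A_j\Subset\Sigma^\circ\setminus\{x_0\}$. The right-tail bound shows that $M_{\kappa\mathcal Z^h}(K)$ is tight from above, uniformly over compact sets $K$ of this kind. Hence $Z<\infty$ almost surely. Estimate (17) removes the restriction on the $A_j$.

Finally, partition $\Sigma$ into small rectangles. The last vertex lies in the cell where $\xi_N$ is largest, and the limiting maxima are almost surely distinct. Refining the partition gives joint convergence of $X_{T_N}/N$ to $x^*$. This proves (a).

The limit of $\xi_N$ is $\log(\kappa Z)$ plus an independent standard Gumbel variable. With the tail bound, this gives the moment formulas in (b). ∎

**Remark (discrete time).** Let $S_N$ be the number of jumps up to $T_N$, which is the cover time of discrete-time simple random walk. The jump rate is $2/\pi$ except on the boundary. Optional stopping of the martingale above shows that the mean time spent on the boundary before $T_N$ is $O(NL^2)$. The compensated jump count at $T_N$ has variance $O(N^2L^2)$. So $E|S_N-\frac2\pi T_N|=O(NL^2)$, and the limit law and the formula for the mean also hold for $\frac\pi2S_N$.

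## References

- [A] Y. Abe, Second-order term of cover time for planar simple random walk, *J. Theoret. Probab.* 34 (2021).
- [BK] D. Belius, N. Kistler, The subleading order of two dimensional cover times, *Probab. Theory Related Fields* 167 (2017).
- [BL] M. Biskup, O. Louidor, Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field, arXiv:1410.4676.
- [CLS] A. Cortines, O. Louidor, S. Saglietti, A scaling limit for the cover time of the binary tree, *Adv. Math.* 391 (2021).
- [DPRZ] A. Dembo, Y. Peres, J. Rosen, O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions, *Ann. of Math.* 160 (2004).
- [DRSV] B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation, *Comm. Math. Phys.* 330 (2014).
- [DRZ] A. Dembo, J. Rosen, O. Zeitouni, Limit law for Brownian cover time of the two-dimensional torus, arXiv:2610.03555.
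- [DZ] J. Ding, O. Zeitouni, Extreme values for two-dimensional discrete Gaussian free field, *Ann. Probab.* 42 (2014).
- [EKMRS] N. Eisenbaum, H. Kaspi, M. Marcus, J. Rosen, Z. Shi, A Ray–Knight theorem for symmetric Markov processes, *Ann. Probab.* 28 (2000).
- [HS] Y. Hu, Z. Shi, Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees, *Ann. Probab.* 37 (2009).
- [K] J.-P. Kahane, Sur le chaos multiplicatif, *Ann. Sci. Math. Québec* 9 (1985).
- [LJ] Y. Le Jan, *Markov Paths, Loops and Fields*, Springer, 2011.
- [LL] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge, 2010.
- [LS1] O. Louidor, S. Saglietti, Tightness for the cover time of wired planar domains, arXiv:2406.11034.
- [LS2] O. Louidor, S. Saglietti, A limit in law for the cover time and last visited vertex of wired planar domains, arXiv:2602.21277.
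- [LW] T. Lupu, W. Werner, A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field, *Electron. Commun. Probab.* 21 (2016).
- [P] E. Powell, Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation, arXiv:1704.06058.
- [S] A. Shamov, On Gaussian multiplicative chaos, arXiv:1407.4418.
- [We] W. Werner, On the spatial Markov property of soups of unoriented and oriented loops, arXiv:1508.03696.
- [Wo] M. D. Wong, Tail universality of critical Gaussian multiplicative chaos, arXiv:1912.02755.
- [Z] Y. Zhou, A limit law for the cover time of the two-dimensional discrete torus, arXiv:2610.01852.
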